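\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Localization for finitely smooth multi-frequency potentials]{Localization on most of the spectrum for multi-frequency quasi-periodic Schr\"odinger operators on $\Z^d$ with finitely smooth potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we consider quasi-periodic (QP) Schr\"odinger operators on $\Z^d$ sampled from an arbitrary $C^k$ function on $\T^b$, where $b,d$ are arbitrary and $k$ is large but finite. For small hopping and most frequency matrices, we prove Anderson localization and dynamical localization outside a small set of energies. If the critical set of the sampling function has measure zero, the localized states carry a fraction of the density of states which tends to one as the hopping tends to zero. For $C^\infty$ Morse functions, the measure of the excluded energies can be made smaller than any given power of the hopping.
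\end{abstract}
\maketitle

\section{Introduction}
Anderson localization for QP operators with a multi-dimensional phase is well understood when the potential is analytic. At large coupling it was proved on $\Z$ by Bourgain-Goldstein \cite{BG00}, and on higher dimensional lattices by Bourgain-Goldstein-Schlag \cite{BGS02}, Bourgain \cite{Bou07} and Jitomirskaya-Liu-Shi \cite{JLS20}. All these proofs use subharmonic function estimates to show that resonant phases are subexponentially rare. Such estimates extend to Gevrey classes \cite{Kle14}, but they are not available in finite smoothness. To our knowledge it has remained open whether a general large $C^k$ or $C^\infty$ potential with several phases has localized states in the bulk of its spectrum. In this paper we show that, for most frequencies and in all dimensions, nearly all of its states are localized.

\subsection{Main result}
Let $b,d\ge1$ and $v:\T^b=\R^b/\Z^b\to\R$. We study the operator on $\ell^2(\Z^d)$ given by
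\begin{equation}\label{model}
(H(\theta,\omega)u)(n)=\eps\sum_{\|n'-n\|_1=1}u(n')+v(\theta+\omega n)u(n).
\end{equation}
Here $\theta\in\T^b$ is the phase, and the frequency $\omega$ is a matrix in $\M:=[0,1]^{b\times d}$. We write $|\cdot|$ for the maximum norm, $\mes$ for Lebesgue measure and $\{\e_n\}$ for the standard basis. The density of states is the probability measure
\[
\mathcal N_\omega(I)=\int_{\T^b}\langle \e_0,\chi_I(H(\theta,\omega))\e_0\rangle\,d\theta .
\]

\begin{thm}[Main Theorem]\label{main}
For all integers $b,d,N\ge1$ there are $k=k(b,d,N)<\infty$ and $c=c(b,d,N)>0$ with the following property. Let $v\in C^k(\T^b;\R)$ and $0<\eps\le\eps_0(v,b,d,N)$. Then there are a set $\Omega\subset\M$ with $\mes(\M\setminus\Omega)\le\eps^c$ and Borel sets $F(\omega)\subset\R$, independent of $\theta$, such that:
\begin{itemize}
\item[1.] For $\omega\in\Omega$ and a.e.\ $\theta$, the spectrum of $H(\theta,\omega)$ in $\R\setminus F(\omega)$ is pure point, and the corresponding eigenfunctions satisfy
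\[
\limsup_{|n|\to\infty}\frac{\log|u(n)|}{|n|}\le-\frac16|\log\eps| .
\]
\item[2.] For $\omega\in\Omega$, a.e.\ $\theta$ and all $q>0$,
\[
\sum_{n\in\Z^d}(1+|n|)^q\,\sup_{t\in\R}\big|\langle \e_n,e^{itH(\theta,\omega)}\chi_{\R\setminus F(\omega)}(H(\theta,\omega))\e_0\rangle\big|<\infty .
\]
\item[3.] We have $\mes F(\omega)\le\eps^{1/5}$. If $v$ is a Morse function, then $\mes F(\omega)\le\eps^N$.
\item[4.] The excluded energies carry few states:
\[
\int_\Omega\mathcal N_\omega(F(\omega))\,d\omega\le\eps^c+\mes\{\theta\in\T^b:\ |\nabla v(\theta)|\le\eps^c\}.
\]
\end{itemize}
\end{thm}

\begin{rem}
Suppose that $\nabla v\ne0$ almost everywhere. Then the bound in item 4 tends to zero with $\eps$. By Chebyshev's inequality, outside a set of frequencies of measure $o(1)$, the exponentially localized states have density $1-o(1)$. Critical points of infinite order are allowed. Item 4 does not follow from item 3, since no H\"older bound on $\mathcal N_\omega$ is known here.
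\end{rem}

\begin{rem}
The proof also gives items 1 and 2 for \emph{every} fixed $\theta$ and a.e.\ $\omega\in\Omega$.
\end{rem}

\begin{rem}
We do not determine the spectral type inside $F(\omega)$, so localization at all energies remains open in this generality. All entries of $\omega$ are used as parameters, as in \cite[Example 2]{JLS20}; we do not treat the family of diagonal matrices of \cite{Bou07}. The value of $k$ is not optimized. Some regularity is necessary, because for $d=1$ a generic continuous $v$ gives no eigenvalues for a.e.\ phase \cite{BD08}.
\end{rem}

\subsection{Previous works}
For $b=d=1$, localization in finite smoothness goes back to Sinai \cite{Sin87} and Fr\"ohlich-Spencer-Wittwer \cite{FSW90}, who treated $C^2$ potentials of cosine type; see also \cite{FV21}. Such potentials on $\Z^d$ were studied in \cite{CD93,Din97,CSZ23}. These arguments rely on the fact that $v(\theta)=E$ has at most two solutions. Still for $b=1$, Eliasson \cite{Eli97} and Klein \cite{Kle05} considered Gevrey potentials on $\Z$, and Cao-Shi-Zhang \cite{CSZ26} considered all non-constant analytic potentials on $\Z^d$.

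For $b\ge2$ the level sets of $v$ are hypersurfaces, and there is no a priori bound on the number of sites resonating together. The most general analytic result is that of \cite{JLS20}. Shi \cite{Shi22} allowed Gevrey hopping, keeping the potential analytic. Klein \cite{Kle14} treated Gevrey potentials on $\Z$ under a transversality condition. In finite smoothness, Chulaevsky-Sinai \cite{CS89} proposed an induction scheme for a special class of two-frequency potentials on $\Z$. Another approach is to vary the potential at every scale, using infinitely many auxiliary parameters, as in Chan \cite{Cha08} and Chulaevsky \cite{Chu12}. It gives results for typical members of a family, but not for a given $v$. For a given non-analytic $v$ and $d=1$, the Lyapunov exponent is known to be positive at most energies under mild assumptions \cite{Bou00,Kru11,SS15}. This does not by itself produce eigenvalues.

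\subsection{New ingredients of the proof}
Our argument is a multi-scale analysis in the sense of Fr\"ohlich-Spencer \cite{FS83}. From \cite{Bou07} we take the idea of finding annuli free of resonances by removing frequencies, and from \cite{BG00} the elimination of double resonances. Polynomial approximation at each scale was used in \cite{Kle05,Kle14}, and power-law resonance thresholds in finite smoothness were used by Berti-Bolle \cite{BB13}. Removing energies in place of a Wegner estimate appears, for $d=1$, in \cite{Kru11}. The following points allow us to combine these tools without any Cartan estimate.

\subsubsection{Resonance estimates without induction}
At scale $R$ we call a phase resonant if a Dirichlet eigenvalue is $R^{-A}$-close to the energy. Decay of Green's functions is not part of this definition. It is therefore stable under replacing $v$ by a polynomial of degree $R^2$, and the resulting semi-algebraic sets have degree $R^C$ with $C$ \emph{independent of $A$}. We remove only the energies at which the eigenvalues are nearly constant on a small cube of phases. The geometry of the remaining resonances is obtained at each scale separately, and exponential decay is recovered afterwards.

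\subsubsection{The weight of the removed energies}
A small set of energies could a priori contain the whole spectrum. We rule this out by following the eigenvalue that starts at $v(\theta)$ through all scales. It stays transversal in $\theta$, and so it avoids the removed energies for most phases.

\subsection{Outline of the proof}
At each scale we define a set $F_j(\omega)$ of flat energies. For most $\omega$ and all $E\notin F_j(\omega)$, every site is surrounded by an annulus without resonant sites (Proposition \ref{geom}). A maximum principle then shows, by induction on $j$, that solutions are exponentially small at non-resonant sites (Proposition \ref{decay}). After double resonances are eliminated, items 1 and 2 follow. Item 3 is Fubini's theorem. Item 4 follows from the construction of an eigenfunction close to $\e_0$ whose eigenvalue lies outside $F(\omega)=\bigcup_jF_j(\omega)$ (Proposition \ref{branch}).

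\subsection{Organization of the paper}
Section \ref{pre} states the lemmas on semi-algebraic sets and the maximum principle, which are proved in the appendices. Section \ref{msa} contains the multi-scale analysis, and Section \ref{proof} the proof of Theorem \ref{main}.

\section{Preliminaries}\label{pre}
Let $\Lambda_r(x)=\{n\in\Z^d:|n-x|\le r\}$ and $\Lambda_r=\Lambda_r(0)$. A \emph{rectangle} is a nonempty product of $d$ finite or infinite intervals of integers. We write $H_Q$ for the Dirichlet restriction of $H$ to a rectangle $Q$. Note that $H_{Q+x}(\theta,\omega)$ is a translate of $H_Q(\theta+\omega x,\omega)$. We call $u:\Z^d\to\mathbb C$ a \emph{solution at energy $E$} if, for some rectangle $Q$, it vanishes off $Q$ and satisfies $(H-E)u=0$ on $Q$. This covers eigenvectors of finite boxes as well as generalized eigenfunctions of $H$. For $t\in\R^b$, $\{t\}\in[0,1)^b$ is its fractional part. Cubes in $\R^m$ are closed and parallel to the axes.

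Let $B\ge2$. A subset of $\R^m$ has \emph{degree at most $B$} if it is a Boolean combination of at most $B$ sets $\{P>0\}$, with $P$ a real polynomial of degree at most $B$. In expressions $B^C$, the exponent depends only on the number of variables. A set of degree at most $B$ meets every line in at most $B^C$ intervals, points being counted as intervals. We use the following form of the Tarski-Seidenberg theorem.

\begin{thm}[{\cite[Theorem 14.16]{BPR06}}]\label{qe}
A coordinate projection of a set of degree at most $B$ has degree at most $B^C$.
\end{thm}

Thus a set defined from sets of degree at most $B$ by a bounded number of quantifiers and logical operations has degree at most $B^C$. The coefficients of the polynomials play no role. For $Y\subset\R^m$ put
\[
Y^{+r}=\{z:\dist(z,Y)\le r\},\qquad Y^{-r}=\{z:\ z+[0,r]^m\subset Y\}.
\]

\begin{lem}\label{tube}
Let $Y\subset\R^m$ have degree at most $B$ and lie in a cube of side $3$. For $0<r\le1$ and $|h|\le1$,
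\[
\mes(Y^{+r}\setminus Y^{-r})\le B^Cr,\qquad \mes\big(Y\triangle(Y+h)\big)\le B^C|h| .
\]
In particular, if $Y$ contains no cube of side $r$, then $\mes Y^{+r}\le B^Cr$.
\end{lem}

The next two lemmas are versions of the frequency elimination lemmas of \cite{BG00} and \cite[Lemma 1.20]{Bou07}. We need them when degree and measure are powers of the same quantity, and we give direct proofs.

\begin{lem}[Substitution of an orbit point]\label{subst}
For each integer $q\ge0$, the following holds for every sufficiently large integer $C_1$, depending only on $b,d,q$. Let $S\subset\M\times[0,1]^b\times[0,1]^q$ have degree at most $B$ and measure at most $\rho^{b+q+1}$, where $0<\rho\le1$. Let $\theta\in[0,1]^b$ and $B^{C_1}\le M\le M'$. Then there is a set $X$ of matrices with $\mes X\le B^{C_1}(\rho+M^{-1})$ such that
\begin{align*}
S'=\{(\omega,y):\ &\omega\notin X,\text{ and }(\omega,\theta+\omega n-\nu,y)\in S\\
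&\text{for some }\nu\in\Z^b,\ n\in\Z^d\text{ with }M\le|n|\le M'\}
\end{align*}
has degree at most $(M')^{C_1}$ and measure at most $(M')^{C_1}\rho$.
\end{lem}

From now on $K:=5b+1$, and $C_1$ is an integer that works for all $q\le bK$.

\begin{lem}\label{chain}
For each integer $a\ge1$ there are positive integers $p$ and $\beta_1<\dots<\beta_K$, depending only on $a,b,d$ and with $\beta_1=C_1a+2$, such that the following holds for $R\ge2K+1$. Let $T\subset\M\times[0,1]^{bK}$ have degree at most $R^a$ and measure at most $R^{-p}$. Then the set of $\omega$ such that
\[
(\omega,\{\omega n_1\},\dots,\{\omega n_K\})\in T\quad\text{for some }n_i\in\Z^d\text{ with }R^{\beta_i}\le|n_i|\le R^{2\beta_i}
\]
has measure at most $R^{-1}$.
\end{lem}

\begin{lem}[Maximum principle]\label{max}
Let $W\subset\Z^d$ be finite, $u:\Z^d\to\mathbb C$, $\gamma>0$ and $R\ge1$. Assume that for each $y\in W$ there is an integer $m\in[1,R]$ with $|u(y)|\le e^{-\gamma m}\max_{\Lambda_m(y)}|u|$. Then for $y\in W$,
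\[
|u(y)|\le\max\{e^{-\gamma|y-z|}|u(z)|:\ z\notin W,\ \dist(z,W)\le R\}.
\]
\end{lem}

Finally we recall Jackson's theorem (see, e.g., \cite{BBL02}). If $g\in C^k([-2,2]^b)$ and $D\ge1$, there is a polynomial $P$ of degree at most $D$ with $|g-P|\le C(b,k)D^{-k}\|g\|_{C^k}$ on $[-1,1]^b$.

\section{Multi-scale analysis}\label{msa}

\subsection{Resonant sites and flat energies}
Let $\alpha\ge2$ and $A\ge1$ be integers, to be fixed in \S\ref{par}, and let $v\in C^k$ with $k=A+1$. Throughout, $\eps$ is small in terms of $v,b,d,\alpha,A$. Define
\[
R_0=\lfloor\eps^{-1/(2A)}\rfloor,\qquad R_{j+1}=R_j^\alpha,\qquad \delta_j=R_j^{-A},\qquad \rho_j=\delta_j^{1/(4b)},
\]
and put $R_{-1}=1$. Then $R_0$ is large and $\eps^{1/2}\le\delta_0\le2\eps^{1/2}$. Let
\[
\Sigma_j(\theta,\omega)=\bigcup_{Q\subset\Lambda_{R_j}}\sigma(H_Q(\theta,\omega)),
\]
the union being over rectangles. Given $(\theta,\omega,E)$, a site $x$ is \emph{$j$-resonant} if
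\[
\dist\big(E,\Sigma_j(\theta+\omega x,\omega)\big)\le\delta_j .
\]

Apply Jackson's theorem with $D=R_j^2$ to $y\mapsto v((d+1)R_jy)$, whose $C^k$ norm is $O(R_j^k)$. The error is $O(R_j^{-k})$, so we obtain a real polynomial $P_j$ with
\begin{equation}\label{approx}
\deg P_j\le R_j^2,\qquad |v(t)-P_j(t)|\le\delta_j\quad\text{for }|t|\le(d+1)R_j .
\end{equation}
For $t\in[0,1]^b$, define $\widetilde\Sigma_j(t,\omega)$ in the same way as $\Sigma_j(t,\omega)$, with $P_j(t+\omega n)$ in place of $v(t+\omega n)$. It has at most $(2R_j+1)^{3d}$ elements. For $r\in\{2,6\}$ let
\[
Z_j^r(\omega,E)=\{t\in[0,1]^b:\ \dist(E,\widetilde\Sigma_j(t,\omega))\le r\delta_j\}.
\]
By \eqref{approx} and the min-max principle,
\begin{equation}\label{res}
x\text{ is $j$-resonant}\quad\Longrightarrow\quad\{\theta+\omega x\}\in Z_j^2(\omega,E).
\end{equation}
The \emph{flat energies} are
\[
F_j(\omega)=\{E:\ Z_j^6(\omega,E)\text{ contains a cube of side }\rho_j\},\qquad F(\omega)=\bigcup_{j\ge0}F_j(\omega).
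\]
We write $\widehat F_j(\omega)=F_j(\omega)^{+\delta_j}$. Multiple resonances at energies that are not flat are described by two sets:
\begin{itemize}
\item $T_j$ is the set of $(\omega,t_1,\dots,t_K)\in\M\times[0,1]^{bK}$ for which there are $\theta\in[0,1]^b$ and $E\notin F_j(\omega)$ with $\{\theta+t_i\}\in Z_j^2(\omega,E)$ for all $i$.
\item For $\theta\in[0,1)^b$, $U_{j,\theta}$ is the set of $(\omega,t)\in\M\times[0,1]^b$ for which there is $E\notin F_j(\omega)$ with $\theta,t\in Z_j^2(\omega,E)$.
\end{itemize}

\begin{lem}\label{thin}
There is an integer $a=a(b,d)\ge1$, independent of $\alpha$, $A$ and $v$, such that for all $j\ge0$:
\begin{itemize}
\item[\textbf{(a).}] $\widehat F_j(\omega)$ is a finite union of closed intervals, and $\mes\widehat F_j(\omega)\le R_j^a\delta_j^{3/4}$.
\item[\textbf{(b).}] $T_j$ and $U_{j,\theta}$ have degree at most $R_j^a$ and measure at most $R_j^a\rho_j$.
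\end{itemize}
\end{lem}

\begin{proof}
We drop the index $j$, except in $F_j$. Below, $C$ depends only on $b,d$. The condition $\lambda\in\widetilde\Sigma(t,\omega)$ means that one of at most $(2R+1)^{2d}$ determinants vanishes. Each is a polynomial in $(t,\omega,\lambda)$ of degree at most $(2R+1)^dR^2$. By Theorem \ref{qe}, the sets $Z^r$, $F_j$, $T$ and $U_\theta$ have degree at most $R^C$, jointly in all their variables.

By Fubini's theorem,
\[
\rho^b\mes F_j(\omega)\le\int_\R\mes Z^6(\omega,E)\,dE\le12\delta(2R+1)^{3d}.
\]
Since $\rho^b=\delta^{1/4}$ and $F_j(\omega)$ consists of at most $R^C$ intervals, \textbf{(a)} follows.

For \textbf{(b)} we fix $\omega$ and estimate the fibers. Lemma \ref{tube} gives
\begin{equation}\label{nonflat}
\mes Z^6(\omega,E)^{+\rho}\le R^C\rho\qquad\text{for }E\notin F_j(\omega).
\end{equation}
The set of $E\notin F_j(\omega)$ with $Z^2(\omega,E)\ne\emptyset$ is bounded in terms of $v$ and $d$. Hence it has a $\delta$-dense subset with at most $R\delta^{-1}=R\rho^{-4b}$ elements. Take also a $\rho$-dense subset of $[0,1]^b$ with at most $(2/\rho)^b$ elements. If $(\omega,t_1,\dots,t_K)\in T$, there are $E'$ and $\theta'$ in these two finite sets such that
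\[
t_i\in Z^6(\omega,E')^{+\rho}-\theta'\pmod{\Z^b}\qquad\text{for all }i .
\]
By \eqref{nonflat}, the fiber of $T$ has measure at most $2^bR\rho^{-5b}(R^C\rho)^K$. As $K=5b+1$, this is the required bound.

Finally, for each $\lambda\in\widetilde\Sigma(\theta,\omega)$ choose $E_\lambda\notin F_j(\omega)$ with $|E_\lambda-\lambda|\le2\delta$, if there is one. An energy in the definition of $U_\theta$ is within $4\delta$ of some $E_\lambda$. So the fiber of $U_\theta$ lies in $\bigcup_\lambda Z^6(\omega,E_\lambda)$, and \eqref{nonflat} applies again.
\end{proof}

\subsection{Choice of the parameters}\label{par}
Take $a$ from Lemma \ref{thin}, and then $p,\beta_1,\dots,\beta_K$ from Lemma \ref{chain}. Put $\beta=\beta_1$ and define, in this order,
\begin{gather*}
\alpha=2\beta_K+6N+6,\qquad p'=C_1(\alpha\beta+1)+2,\\
A=4b\big(a+p+(b+1)p'\big)+4d\beta+8,\qquad k=A+1,\qquad c=\frac1{3A}.
\end{gather*}
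There is no circularity, because $a$ does not depend on $\alpha$ or $A$. Lemma \ref{thin} now gives
\begin{equation}\label{small}
\mes\widehat F_j(\omega)\le\delta_j^{1/2},\qquad \mes T_j\le R_j^{-p},\qquad \mes U_{j,\theta}\le R_j^{-(b+1)p'} .
\end{equation}
We also set $L_j=2R_j^\beta$. Note that $R_j\le L_j\le R_{j+1}$.

\subsection{Elimination of multiple resonances}

\begin{prop}\label{geom}
For each $j\ge0$ we have the following.
\begin{itemize}
\item[\textbf{(a).}] There is $X_j\subset\M$ with $\mes X_j\le R_j^{-1}$ and the following property. If $\omega\notin X_j$, $E\notin F_j(\omega)$, $\theta\in\T^b$ and $x\in\Z^d$, then for some $M\in\{R_j^{\beta_1},\dots,R_j^{\beta_K}\}$ no site $y$ with $M\le|y-x|\le M^2$ is $j$-resonant.
\item[\textbf{(b).}] There is a Borel set $\mathcal D_j\subset\T^b\times\M$ with $\mes\{\omega:(\theta,\omega)\in\mathcal D_j\}\le R_j^{-1}$ for every $\theta$, and the following property. If $(\theta,\omega)\notin\mathcal D_j$, $E\notin F_j(\omega)$ and the origin is $j$-resonant, then no site $y$ with $L_j/2\le|y|\le2L_{j+1}$ is $j$-resonant.
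\end{itemize}
\end{prop}

\begin{proof}
Let $X_j$ be the set of frequencies given by Lemma \ref{chain} for $T=T_j$ and $R=R_j$. Suppose that each of the $K$ annuli around $x$ contains a $j$-resonant site $x+n_i$. Then \eqref{res} shows that $(\omega,\{\omega n_1\},\dots,\{\omega n_K\})\in T_j$, with $\{\theta+\omega x\}$ as the phase in the definition of $T_j$. Thus $\omega\in X_j$, which proves \textbf{(a)}.

Identify $\T^b$ with $[0,1)^b$. Let $\mathcal D_j$ be the set of $(\theta,\omega)$ such that $(\omega,\{\theta+\omega y\})\in U_{j,\theta}$ for some $y$ with $L_j/2\le|y|\le2L_{j+1}$. It is semi-algebraic, and it has the stated property by \eqref{res}. Apply Lemma \ref{subst} to $U_{j,\theta}$ with
\[
q=0,\quad B=R_j^a,\quad M=R_j^\beta,\quad M'=R_j^{\alpha\beta+1}\ge2L_{j+1},\quad\rho=R_j^{-p'} .
\]
The section of $\mathcal D_j$ at $\theta$ lies in $X\cup S'$, so its measure is at most $3R_j^{-2}\le R_j^{-1}$.
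\end{proof}

Put $X_\infty=\bigcup_jX_j$. Then $\mes X_\infty\le2/R_0\le\eps^c$.

\subsection{Decay at non-resonant sites}
Define
\[
\gamma_0=-\log(2d\eps^{1/2}),\qquad\gamma_{j+1}=(1-4/R_j)\gamma_j .
\]
For small $\eps$ we have $\gamma_j\ge\gamma:=\frac13|\log\eps|\ge1$ for all $j$.

\begin{prop}\label{decay}
Let $j\ge0$, $\theta\in\T^b$, $\omega\notin X_\infty$ and $E\notin\bigcup_{i<j}F_i(\omega)$. Let $u$ be a solution at energy $E$. If $x$ is not $j$-resonant, there is an integer $m\in[R_{j-1},R_j]$ such that
\[
|u(x)|\le e^{-\gamma_jm}\max_{\Lambda_m(x)}|u| .
\]
\end{prop}

\begin{proof}
Let $Q$ be the rectangle associated with $u$. We may assume that $x\in Q$ and, after a translation, that $x=0$.

If the origin is not $0$-resonant, the rectangle $\{0\}$ gives $|v(\theta)-E|>\delta_0\ge\eps^{1/2}$. The equation at the origin then yields the claim for $j=0$, with $m=1$.

Assume the proposition for $j$. Let $E\notin\bigcup_{i\le j}F_i(\omega)$, and suppose that the origin is not $(j+1)$-resonant. By Proposition \ref{geom}\textbf{(a)}, there is an integer $M\in[R_j,R_j^{\beta_K}]$ such that $W=\{y:M\le|y|\le M^2\}$ has no $j$-resonant site. Put $m=M^2+M\in[R_j,R_{j+1}]$ and
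\[
u_{\rm in}=\max_{\Lambda_M}|u|,\qquad u_{\rm mid}=\max_{|y|=2M+1}|u(y)|,\qquad u_{\rm out}=\max_{\Lambda_m}|u| .
\]
The induction hypothesis allows us to use Lemma \ref{max} on $W$, and we get
\begin{equation}\label{mid}
u_{\rm mid}\le\max\big(e^{-\gamma_jM}u_{\rm in},\ e^{-\gamma_j(M^2-2M)}u_{\rm out}\big).
\end{equation}
The set $Q'=Q\cap\Lambda_{2M}$ is a rectangle in $\Lambda_{R_{j+1}}$. Hence $\|(H_{Q'}-E)^{-1}\|\le\delta_{j+1}^{-1}\le M^{\alpha A}$. For $n\in Q'$,
\[
\big((H_{Q'}-E)u|_{Q'}\big)(n)=-\eps\sum_{n'\notin Q',\ \|n'-n\|_1=1}u(n').
\]
Each $n'$ in this sum either lies outside $Q$, where $u$ vanishes, or satisfies $|n'|=2M+1$. Since $M\ge R_0$ is large,
\begin{equation}\label{in}
u_{\rm in}\le2d(4M+1)^dM^{\alpha A}u_{\rm mid}\le e^{M/2}u_{\rm mid}.
\end{equation}
Insert \eqref{mid} into \eqref{in}. As $e^{M/2-\gamma_jM}<1$, we conclude that
\[
|u(0)|\le u_{\rm in}\le e^{-\gamma_j(M^2-3M)}u_{\rm out}\le e^{-\gamma_{j+1}m}u_{\rm out}.
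\]
The last step uses $M^2-3M\ge(1-4/M)m$.
\end{proof}

\begin{cor}\label{alt}
Let $\omega\notin X_\infty$, $(\theta,\omega)\notin\mathcal D_j$ and $E\notin\bigcup_{i\le j}F_i(\omega)$. Let $u$ be a solution at energy $E$, and put $\|u\|_j=\max_{\Lambda_{3L_{j+1}}}|u|$.
\begin{itemize}
\item[\textbf{(a).}] If the origin is not $j$-resonant, then $|u(0)|\le e^{-R_{j-1}}\|u\|_j$.
\item[\textbf{(b).}] If the origin is $j$-resonant, then $|u(y)|\le e^{-\gamma|y|/2}\|u\|_j$ for $L_j\le|y|\le L_{j+1}$.
\end{itemize}
\end{cor}

\begin{proof}
Item \textbf{(a)} is contained in Proposition \ref{decay}. In case \textbf{(b)}, the set $W=\{y:L_j/2\le|y|\le2L_{j+1}\}$ has no $j$-resonant site, by Proposition \ref{geom}\textbf{(b)}. Apply Proposition \ref{decay} and Lemma \ref{max} on $W$, noting that $|y-z|\ge|y|/2$ whenever $L_j\le|y|\le L_{j+1}$ and $z\notin W$.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}
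Call $(\theta,\omega)$ \emph{typical} if $\omega\notin X_\infty$ and, for each $x\in\Z^d$, the pair $(\theta+\omega x,\omega)$ belongs to only finitely many $\mathcal D_j$. The map $(\theta,\omega)\mapsto(\theta+\omega x,\omega)$ preserves measure and $\sum_j\mes\mathcal D_j<\infty$. By the Borel-Cantelli lemma, almost every pair with $\omega\notin X_\infty$ is typical. Let $\Omega$ be the set of $\omega$ for which $(\theta,\omega)$ is typical for a.e.\ $\theta$. Then $\mes(\M\setminus\Omega)\le\eps^c$.

For the fixed-phase statement in Remark 1.2, fix $\theta$ and $x$, and consider the set
\[
\{(\omega,t):\ (\omega,t)\in U_{j,\{\theta+\omega x\}}\}.
\]
Its measure is at most $R_j^a\rho_j$, because the estimate in Lemma \ref{thin} was proved fiber by fiber. Its degree is at most $C(x)R_j^C$, with $C=C(b,d)$ as in that proof. We may take $a>C$, so this is at most $R_j^a$ for large $j$. Apply Lemma \ref{subst} as in Proposition \ref{geom}\textbf{(b)}, now with $M=R_j^\beta/2$ and $n=x+y$. It gives $\mes\{\omega:(\theta+\omega x,\omega)\in\mathcal D_j\}\le R_j^{-1}$ for large $j$. So for every $\theta$, the pair $(\theta,\omega)$ is typical for a.e.\ $\omega\in\Omega$.

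\subsection{Anderson localization}
Fix a typical pair. By Schnol's theorem, the spectral measures of $H$ are carried by the set of $E$ for which $Hu=Eu$ has a nonzero polynomially bounded solution. Let $u$ be such a solution, with $E\notin F(\omega)$. Typicality is invariant under lattice translations, so we may assume that $u(0)\ne0$.

For $j\ge1$ we have $L_{j+1}=2R_{j-1}^{\alpha^2\beta}$. Thus $\|u\|_j$ is bounded by a fixed power of $R_{j-1}$, and case \textbf{(a)} of Corollary \ref{alt} is impossible for large $j$. Hence case \textbf{(b)} holds for all large $j$. The ranges $L_j\le|y|\le L_{j+1}$ cover all large $y$, and on each of them $\|u\|_j$ is bounded by a fixed power of $|y|$. Therefore
\[
\limsup_{|y|\to\infty}\frac{\log|u(y)|}{|y|}\le-\frac\gamma2=-\frac16|\log\eps| .
\]
In particular $E$ is an eigenvalue. There are only countably many eigenvalues, so the spectral measures are pure point on $\R\setminus F(\omega)$. This proves item 1.

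\subsection{Dynamical localization}
Fix a typical pair, and let $\{u_s\}$ be an orthonormal basis of eigenfunctions for the range of $\chi_{\R\setminus F(\omega)}(H)$. Let $j$ be large, depending only on $(\theta,\omega)$, and let $L_j\le|y|\le L_{j+1}$. In both cases of Corollary \ref{alt},
\[
|u_s(0)u_s(y)|\le e^{-R_{j-1}}\|u_s\|_j^2\le e^{-R_{j-1}}\sum_{z\in\Lambda_{3L_{j+1}}}|u_s(z)|^2 .
\]
Summing over $s$ and using Bessel's inequality, we obtain
\[
\sup_{t}\big|\langle\e_y,e^{itH}\chi_{\R\setminus F(\omega)}(H)\e_0\rangle\big|\le\sum_s|u_s(0)u_s(y)|\le(6L_{j+1}+1)^de^{-R_{j-1}} .
\]
Since $|y|\le L_{j+1}=2R_{j-1}^{\alpha^2\beta}$, the right side decays faster than any power of $|y|$. This proves item 2.

\subsection{Measure of the excluded energies}
By \eqref{small},
\[
\mes F(\omega)\le\sum_{j\ge0}\delta_j^{1/2}\le2\delta_0^{1/2}\le\eps^{1/5}.
\]
Now let $v$ be a Morse function. Near each point some directional derivative of order one or two is bounded away from zero. Integration along lines in that direction and compactness give $\mes\{|v-E|\le\delta\}\le C(v)\delta^{1/2}$ for all $E$ and all $0<\delta\le1$.

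If $t\in Z_0^6(\omega,E)$, then $|v(t+\omega n)-E|\le7\delta_0+2d\eps\le8\delta_0$ for some $n\in\Lambda_{R_0}$. As $A>4d$,
\[
\mes Z_0^6(\omega,E)\le C(v)(2R_0+1)^d(8\delta_0)^{1/2}<\delta_0^{1/4}=\rho_0^b .
\]
Hence $F_0(\omega)=\emptyset$, and $\mes F(\omega)\le2\delta_1^{1/2}\le2\eps^{\alpha/6}\le\eps^N$. This proves item 3.

\subsection{Density of the localized states}
Let $\tau=1/R_0\le\eps^c$ and $\Theta=\{\theta:|\nabla v(\theta)|\ge\tau\}$. A real unit vector $\psi$ is called \emph{peaked} if $\|\psi-\e_0\|\le\eps^{1/3}$. Vectors on a box are extended by zero. In this subsection $C$ may depend on $v,b,d$.

\begin{lem}\label{trans}
Let $Q\ni0$ be a finite rectangle, $\omega\in\M$, and $I$ a finite union of closed intervals. Let $G$ be the set of $\theta\in\Theta$ such that $H_Q(\theta,\omega)$ has a peaked eigenvector with eigenvalue in $I$. Then $\mes G\le C\tau^{-2}\mes I$.
\end{lem}

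\begin{proof}
Let $\psi,\psi'$ be peaked eigenvectors at phases $\theta,\theta'$, with eigenvalues $E,E'$. The diagonal matrix
\[
D=H_Q(\theta,\omega)-H_Q(\theta',\omega)-\big(v(\theta)-v(\theta')\big)
\]
satisfies $D\e_0=0$ and $\|D\|\le C|\theta-\theta'|$. Moreover,
\[
\big(E-E'-v(\theta)+v(\theta')\big)\langle\psi,\psi'\rangle=\langle\psi,D\psi'\rangle=\langle\psi-\e_0,D(\psi'-\e_0)\rangle .
\]
Since $\langle\psi,\psi'\rangle\ge1/2$, it follows that
\begin{equation}\label{lip}
|E-E'-v(\theta)+v(\theta')|\le C\eps^{2/3}|\theta-\theta'|\le\tfrac\tau4|\theta-\theta'| .
\end{equation}
Divide $[0,1]^b$ into equal cubes of side $r\ge\tau/C$, on each of which $\nabla v$ varies by at most $\tau/2$. On a cube that meets $\Theta$, some partial derivative $\partial_iv$ has modulus at least $\tau/2$. If $\theta,\theta'\in G$ lie in this cube on a line in the $i$-th direction, \eqref{lip} gives $|E-E'|\ge\tau|\theta-\theta'|/4$. Treating each component of $I$ separately, we see that $G$ meets each such segment in a set of length at most $4\tau^{-1}\mes I$. Hence $\mes G\le r^{-b}\cdot r^{b-1}\cdot4\tau^{-1}\mes I$.
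\end{proof}

Write $H_j=H_{\Lambda_{L_j}}(\theta,\omega)$. Let $\mathcal B\subset\T^b\times\M$ be the set of pairs for which at least one of the following holds:
\begin{itemize}
\item[(B1)] $\theta\notin\Theta$, or $\omega\in X_\infty$, or $(\theta,\omega)\in\bigcup_j\mathcal D_j$;
\item[(B2)] $\theta\in\Theta$, and $|v(\theta+\omega n)-v(\theta)|\le\delta_0$ for some $0<|n|\le L_0$;
\item[(B3)] $\theta\in\Theta$, and some $H_j$ has a peaked eigenvector with eigenvalue in $\widehat F_j(\omega)$.
\end{itemize}
The set (B1) has measure at most $\mes(\T^b\setminus\Theta)+4/R_0$. For $n\neq0$, the pair $(\theta,\theta+\omega n)$ is uniformly distributed on $\T^{2b}$. So Lemma \ref{trans} with $Q=\{0\}$ bounds the measure of (B2) by $CL_0^d\tau^{-2}\delta_0\le1/R_0$. The same lemma and \eqref{small} bound the measure of (B3) by $C\tau^{-2}\sum_j\delta_j^{1/2}\le1/R_0$. Thus
\begin{equation}\label{bad}
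\mes\mathcal B\le\mes\{|\nabla v|\le\eps^c\}+6/R_0 .
\end{equation}

The next proof continues an isolated eigenvalue from one box to the next. This is the simple resonance step of \cite{FSW90}; see \cite[Section 3]{CSZ23} for its form on $\Z^d$.

\begin{prop}\label{branch}
If $(\theta,\omega)\notin\mathcal B$, then $H(\theta,\omega)$ has a peaked eigenvector whose eigenvalue is not in $F(\omega)$.
\end{prop}

\begin{proof}
Let $\zeta_j=e^{-L_j/4}$. For small $\eps$ we have $\zeta_j\le\delta_{j+1}/2$ and $\sum_j\zeta_j/\delta_j\le\eps$. We construct eigenvalues $E_j$ of $H_j$, with real unit eigenvectors $\psi_j$, such that:
\begin{itemize}
\item[(i)] $E_j$ is simple, and all other eigenvalues of $H_j$ are at distance at least $\delta_j/2$ from it;
\item[(ii)] $|\psi_j(y)|\le e^{-L_j/2}$ for $|y|=L_j$;
\item[(iii)] $|E_0-v(\theta)|\le2d\eps$ and $\|\psi_0-\e_0\|\le C\eps^{1/2}$, while for $j\ge1$,
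\[
|E_j-E_{j-1}|\le\zeta_{j-1},\qquad\|\psi_j-\psi_{j-1}\|\le10\zeta_{j-1}/\delta_{j-1}.
\]
\end{itemize}

\emph{The initial scale.} Since (B2) fails, $v(\theta)$ is separated by more than $\delta_0$ from the other diagonal entries of $H_0$. The hopping has norm at most $2d\eps\ll\delta_0$. This gives (i) and (iii). For $y\in\Lambda_{L_0}\setminus\{0\}$, the eigenvalue equation gives
\[
|\psi_0(y)|\le4d\eps\delta_0^{-1}\max_{\Lambda_1(y)}|\psi_0|\le e^{-1}\max_{\Lambda_1(y)}|\psi_0| .
\]
Lemma \ref{max} yields $|\psi_0(y)|\le e^{-|y|}$, and hence (ii).

\emph{The induction step.} Assume (i)--(iii) up to the index $j$, and let
\[
J_j=[E_j-\delta_j/4,\ E_j+\delta_j/4].
\]
By (iii), each $\psi_i$ with $i\le j$ is peaked. Since (B3) fails, $\dist(E_i,F_i(\omega))>\delta_i$. Also $|E_j-E_i|\le2\zeta_i$. Therefore
\begin{equation}\label{avoid}
J_j\cap F_i(\omega)=\emptyset\qquad\text{for all }i\le j .
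\end{equation}
The origin is $j$-resonant at every energy in $J_j$. For $j=0$ this is seen from the rectangle $\{0\}$. For $j\ge1$ it is seen from the rectangle $\Lambda_{L_{j-1}}\subset\Lambda_{R_j}$ and its eigenvalue $E_{j-1}$.

By (ii),
\begin{equation}\label{trial}
\|(H_{j+1}-E_j)\psi_j\|=\|(H-E_j)\psi_j\|\le\zeta_j .
\end{equation}
So $H_{j+1}$ has an eigenvalue $E_{j+1}$ with $|E_{j+1}-E_j|\le\zeta_j$.

Let $\varphi$ be any real unit eigenvector of $H_{j+1}$ with eigenvalue $E\in J_j$. Since (B1) fails and \eqref{avoid} holds, Corollary \ref{alt}\textbf{(b)} gives
\begin{equation}\label{tail}
|\varphi(y)|\le e^{-|y|/2}\qquad\text{for }L_j\le|y|\le L_{j+1}.
\end{equation}
Let $\varphi'$ be the restriction of $\varphi$ to $\Lambda_{L_j}$. Then $\|\varphi-\varphi'\|\le\zeta_j$ and $\|(H_j-E)\varphi'\|\le\zeta_j$. The eigenvalues of $H_j$ other than $E_j$ are at distance at least $\delta_j/4$ from $E$. Hence
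\[
\|\varphi-\langle\varphi,\psi_j\rangle\psi_j\|\le\zeta_j+4\zeta_j/\delta_j\le5\zeta_j/\delta_j .
\]
Two orthogonal unit vectors cannot both satisfy this inequality. Thus $E_{j+1}$ is simple and is the only eigenvalue of $H_{j+1}$ in $J_j$, which gives (i). Its eigenvector satisfies (ii) by \eqref{tail}, and (iii) after a choice of sign. The induction is complete.

By (iii), $\psi_j$ converges to a peaked vector $\psi$, and $E_j$ converges to a number $E_\infty$ that lies in every $J_j$. By \eqref{trial}, $H\psi=E_\infty\psi$. By \eqref{avoid}, $E_\infty\notin F(\omega)$.
\end{proof}

For $(\theta,\omega)\notin\mathcal B$ and $\psi$ as in Proposition \ref{branch},
\[
\langle\e_0,\chi_{F(\omega)}(H)\e_0\rangle=\|\chi_{F(\omega)}(H)(\e_0-\psi)\|^2\le\eps^{2/3}.
\]
Integrating and using \eqref{bad}, we find
\[
\int_\Omega\mathcal N_\omega(F(\omega))\,d\omega\le\eps^{2/3}+6/R_0+\mes\{|\nabla v|\le\eps^c\}.
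\]
Since $\eps^{2/3}+6/R_0\le\eps^c$, this proves item 4 and completes the proof of Theorem \ref{main}. \qed

\appendix

\section{Proof of Lemma \ref{tube}}
Let $f_1,\dots,f_m$ be the coordinate vectors of $\R^m$. Consider the operations
\[
Y\mapsto Y+[-2r,2r]f_i,\qquad Y\mapsto\{z:\ z+[0,r]f_i\subset Y\}.
\]
A line parallel to $f_i$ meets $Y$ in at most $B^C$ intervals, so each operation changes the measure by at most $B^Cr$. By Theorem \ref{qe}, the new set has degree at most $B^C$. Performing the first operation successively for $i=1,\dots,m$ produces a set containing $Y^{+r}$. Performing the second produces $Y^{-r}$. This proves the first estimate. The second follows because $(Y\pm h)\setminus Y\subset Y^{+|h|}\setminus Y$, and $Y\setminus(Y+h)$ is a translate of $(Y-h)\setminus Y$. \qed

\section{Proof of Lemma \ref{subst}}
Put $m=b+q$, and let $S_\omega\subset[0,1]^m$ be the fiber of $S$ over $\omega$. It is empty for $\omega\notin\M$, and the distance to the empty set is $+\infty$. By Lemma \ref{tube} there is an integer $J$ with $4\le J\le B^C$ and the following property:
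\begin{itemize}
\item[$(*)$] if $Y\subset\R^m$ has degree at most $B+2m$, lies in a cube of side $3$ and contains no cube of side $2/J$, then $\mes Y^{+2/J}<1$.
\end{itemize}
We take $C_1$ so large that $M\ge J$.

\emph{Step 1: the set $X$.} Let $X_*$ be the set of $\omega$ such that $S_\omega$ contains a cube of side $\rho$. Then $\mes X_*\le\rho^{-m}\mes S\le\rho$.

Let $\mathcal H$ be the set of $b\times d$ matrices with at most one nonzero column and with entries in $\{0,\rho/J,2\rho/J,\dots,\rho\}$. It has at most $d(J+1)^b$ elements. For $h\in\mathcal H$ let
\[
X_h=\{\omega:\ \text{there is }z\in S_{\omega+h}\text{ with }\dist(z,S_\omega)>M\rho/J\},
\]
and put $X=X_*\cup\bigcup_{h\in\mathcal H}X_h$. This set has degree at most $B^C$.

For $\omega\in X_h$ we select a point $z(\omega)$ as in the definition of $X_h$, one coordinate at a time. Given the previous coordinates, the admissible values of the next one form a finite union of intervals in $[0,1]$, and we take the midpoint of its leftmost component. This rule involves a bounded number of quantifiers, so the graph of $z$ has degree at most $B^C$. Put $z=0$ off $X_h$. For $s>0$ the set $Y_{i,s}=\{\omega:z_i(\omega)>s\}$ lies in $[-1,1]^{b\times d}$ and has degree at most $B^C$. By Lemma \ref{tube},
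\[
\int|z_i(\omega)-z_i(\omega-h)|\,d\omega=\int_0^1\mes\big(Y_{i,s}\triangle(Y_{i,s}+h)\big)\,ds\le B^C\rho .
\]
If both $\omega$ and $\omega-h$ lie in $X_h$, then $z(\omega-h)\in S_\omega$, and so $|z(\omega)-z(\omega-h)|>M\rho/J$. By Chebyshev's inequality, these $\omega$ form a set of measure at most $B^CJ/M$. The rest of $X_h$ is $X_h\setminus(X_h+h)$, which has measure at most $B^C\rho$ by Lemma \ref{tube}. Summing over $h$ gives $\mes X\le B^C(\rho+M^{-1})$.

\emph{Step 2: one orbit point.} If $M'\rho>1$, the measure bound for $S'$ is trivial. So assume that $M'\rho\le1$. Fix $\nu$ and $n$ with $M\le|n|\le M'$. Put $\ell=|n|\rho$ and
\[
Y_{n,\nu}=\{(\omega,y):\ (\omega,\theta+\omega n-\nu,y)\in S\}.
\]
This set has degree at most $B$. We claim that
\begin{equation}\label{claim}
(\omega,y)\in Y_{n,\nu}^{-\ell}\quad\Longrightarrow\quad\omega\in X .
\end{equation}
Suppose that $(\omega,y)\in Y_{n,\nu}^{-\ell}$ and $\omega\notin X$. Choose $i$ with $|n_i|=|n|$. For every $h\in\mathcal H$ supported in the $i$-th column and every $y'\in[0,\ell]^q$, the point
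\[
(\theta+\omega n-\nu+hn,\ y+y')
\]
belongs to $S_{\omega+h}$. As $\omega\notin X_h$, its distance to $S_\omega$ is at most $M\rho/J\le\ell/J$. These points are $\ell/J$-dense in a cube $\Gamma\subset\R^m$ of side $\ell$. Let $\Gamma'$ be the concentric cube of side $3\ell$. Then $\Gamma\subset(S_\omega\cap\Gamma')^{+2\ell/J}$.

On the other hand, $\omega\notin X_*$ and $\rho=\ell/|n|\le\ell/J$. So $S_\omega$ contains no cube of side $2\ell/J$. The set $\ell^{-1}(S_\omega\cap\Gamma')$ therefore contradicts $(*)$, and \eqref{claim} is proved.

\emph{Step 3: conclusion.} At most $(CM')^{b+d}$ of the sets $Y_{n,\nu}$ are nonempty. Together with the degree bound for $X$, this gives the degree bound for $S'$, whatever the size of $M'\rho$. When $M'\rho\le1$, \eqref{claim} and Lemma \ref{tube} give
\[
\mes S'\le\sum_{n,\nu}\mes\big(Y_{n,\nu}\setminus Y_{n,\nu}^{-|n|\rho}\big)\le(CM')^{b+d}B^CM'\rho .
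\]
Since $2\le B\le M'$, the lemma holds for all large $C_1$. \qed

\section{Proof of Lemma \ref{chain}}
Put $a_0=a$ and, for $i=1,\dots,K$,
\[
\beta_i=C_1a_{i-1}+2,\qquad a_i=2C_1\beta_i .
\]
Then define $p_K=2$ and $p_{i-1}=(bK+1)(p_i+a_i)$, and let $p=p_0$.

Start with $T^{(0)}=T$. Suppose that $T^{(i-1)}\subset\M\times[0,1]^{b(K-i+1)}$ has degree at most $R^{a_{i-1}}$ and measure at most $R^{-p_{i-1}}$. Apply Lemma \ref{subst} to it with
\[
\theta=0,\quad q=b(K-i),\quad B=R^{a_{i-1}},\quad M=R^{\beta_i},\quad M'=R^{2\beta_i},\quad\rho=R^{-p_i-a_i}.
\]
We obtain a set $X^{(i)}$ of measure at most $2R^{-2}$, and a set $T^{(i)}:=S'$ of degree at most $R^{a_i}$ and measure at most $R^{-p_i}$.

Let $\omega,n_1,\dots,n_K$ be as in the statement, and suppose that $\omega\notin\bigcup_iX^{(i)}$. By induction, $(\omega,\{\omega n_{i+1}\},\dots,\{\omega n_K\})\in T^{(i)}$ for each $i$. In particular $\omega\in T^{(K)}$. The set in question therefore has measure at most $(2K+1)R^{-2}\le R^{-1}$. \qed

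\section{Proof of Lemma \ref{max}}
Put $y_0=y$. As long as $y_i\in W$, let $m_i$ be the radius given by the hypothesis, and let $y_{i+1}$ be a point of $\Lambda_{m_i}(y_i)$ at which $|u|$ is largest. Then
\[
|u(y)|\le e^{-\gamma(m_0+\dots+m_{i-1})}|u(y_i)|,\qquad m_0+\dots+m_{i-1}\ge\max(i,|y-y_i|).
\]
If the sequence never leaves the finite set $W$, then $u(y)=0$. Otherwise its first point outside $W$ is within distance $R$ of $W$, and it gives the required bound. \qed

\end{document}
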